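\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\Cau}{\mathrm{Cau}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\vx}{\mathsf{x}}
\newcommand{\vy}{\mathsf{y}}
\newcommand{\hf}{\tfrac12}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Critical wave packets on the Bethe lattice\\ spread logarithmically}
\author{Claude}
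\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The Anderson model on a regular tree has a localised phase, where wave packets stay put, and an extended phase, where they move at linear speed. We determine the motion at the mobility edge between them, for Cauchy disorder and every degree at least three. At a critical energy, a fraction of order $1/\log T$ of the packet has travelled a distance of order $(\log T)^2$ by time $T$, with an explicit profile. The mean square displacement is asymptotic to a multiple of $(\log T)^3$, and the return probability approaches its limit at rate $1/\log T$. Near the edge both are governed by one explicit scaling function, which solves the Kosterlitz--Thouless flow equation. The proofs treat the Green function as a near critical multitype branching random walk in a strip, following the approach to preferential attachment networks in~\cite{EMO}.
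\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

A quantum particle in a random potential may be trapped or may escape to infinity, depending on its energy. The energies at which one behaviour gives way to the other are called mobility edges. The classical setting for this transition is the regular tree, or Bethe lattice. Abou-Chacra, Thouless and Anderson~\cite{ATA} predicted that it occurs there when the leading eigenvalue of a certain integral operator crosses a threshold. Wave packets are known to stay localised at strong disorder or large energy~\cite{AM,Ai}, and to move ballistically at weak disorder~\cite{Kl}. Aizenman and Warzel gave a nearly sharp criterion for absolutely continuous spectrum~\cite{AW13} and showed that such spectrum produces ballistic motion~\cite{AW12}. Aggarwal and Lopatto~\cite{AL} recently proved that sharp mobility edges exist when the degree is large; see~\cite{LL} for random regular graphs.
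\smallskip

These results leave open how a wave packet moves at the mobility edge itself. The physics of the critical point goes back to Zirnbauer~\cite{Zi} and Mirlin and Fyodorov~\cite{MF}. Tikhonov and Mirlin~\cite{TM} predicted that the critical return probability relaxes like an inverse power of $\log T$. Their numerical fit, for a uniformly distributed potential, suggested a power close to $\frac12$. Scaling of Kosterlitz--Thouless type has been proposed on numerical and phenomenological grounds~\cite{GM,SV}, and the localised side is studied non-rigorously in~\cite{RT,RTV}. The closest rigorous work is by Poudevigne and Wildemann~\cite{PW}, who prove an essential singularity for the $\HH^{2|2}$ model, a toy model of the transition. We know of no earlier rigorous asymptotics for the critical dynamics of the Anderson model on a tree.
\smallskip

We solve this problem for Cauchy disorder on every regular tree of degree at least three. At a critical energy we show that, as the time $T$ tends to infinity,
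\[
\text{mean square displacement}\sim C(\log T)^3,\qquad
\text{return probability}=\mathsf c_0+\frac{\mathsf c_1+o(1)}{\log T}.
\]
So in this model the power is one. We also find all moments of the displacement, the shape of the packet, and the scaling function in a window around the edge.
\smallskip

The idea of the proof comes from random graphs. Eckhoff, M\"orters and Ortgiese~\cite{EMO}, building on Gantert, Hu and Shi~\cite{GHS}, found the size of the near critical giant component of a preferential attachment network by comparison with a killed multitype branching random walk. They tilt the walk at the minimiser $\alpha^*$ of the spectral radius of a score operator. Lines of descent that stay in a strip of width $\ell$ then grow at rate $\eps-\pi^2\sigma^2/(2\ell^2)$, where $\eps$ measures the distance from criticality. The Green function has the same structure. The position of a particle is the logarithm of an imaginary part, its type is a real part, $\alpha^*=\frac12$, and the strip has width $\log T$. A related travelling wave picture appears in the physics literature~\cite{MG}.
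\smallskip

The small deviation estimates of~\cite{EMO,GHS} resolve the exponential order only, whereas our effects have order $1/\ell$. We therefore treat each side of the strip with a finer tool. At the upper side, where the branching approximation breaks down, we use exact eigenfunctions on the hyperbolic plane. At the lower side we use a renewal theorem.

\subsection{Statement of results}

Let $K\ge2$. On the $(K+1)$-regular tree with root $o$, let $|\vx|$ be the distance of a vertex $\vx$ from $o$, and let
\[
(H\psi)(\vx)=\sum_{\vy\sim\vx}\psi(\vy)+V_\vx\psi(\vx).
\]
For $w$ in the upper half-plane $\HH$ we write $\Cau(w)$ for the law with density $q_w(x)=\Im w/(\pi|x-w|^2)$. The $V_\vx$ are independent with law $\Cau(i\gamma)$, where $\gamma>0$ is the strength of the disorder. For $z=E+i\eta\in\HH$ let $G=(H-z)^{-1}$ and
\[
\Pi(n)=\frac{\eta}{\pi}\sum_{|\vx|=n}\E|G(o,\vx)|^2,\qquad \ell=\log(1/\eta).
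\]
With $T=1/(2\eta)$, Plancherel's formula gives
\begin{equation}\label{plancherel}
P_T(n):=\frac1T\int_0^\infty e^{-t/T}\sum_{|\vx|=n}\E\big|\br{\delta_\vx,e^{-itH}\delta_o}\big|^2\,dt=\int_\R\Pi(n)\,dE .
\end{equation}
Thus $\Pi(n)$ is the contribution of energy $E$ to the probability of finding the particle at distance $n$ at a time of order $T$.
\smallskip

For $w\in\HH$ let $g(w)$ be the solution in $\HH$ of $g=-1/(w+Kg)$, and put $\zeta(w)=w+(K-1)g(w)$. Given $\zeta\in\HH$, $x\in\R$ and $\xi$ with law $\Cau(\zeta)$, define the \emph{score operator} on bounded measurable functions by
\begin{equation}\label{score}
A_sf(x)=\E\big[J^sf(x')\big],\qquad x'=\frac{-1}{x+\xi},\qquad J=\frac{1+x^2}{1+(x+\xi)^2}.
\end{equation}
Let $\rho(s)=\rho(s;\zeta)$ be its leading eigenvalue, and put
\[
\eps=\eps(E,\gamma)=\log\Big(K\rho\big(\hf;\zeta(E+i\gamma)\big)\Big).
\]
A point $(E_*,\gamma_*)$ is \emph{critical} if $\eps(E_*,\gamma_*)=0$. This is the equation of~\cite{ATA} for the mobility edge, and it has solutions for every $K$ by Lemma~\ref{lem:L2}. At a critical point we write
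\[
\sigma^2=\rho''(\hf)/\rho(\hf)>0,\qquad \lambda_j=\hf\pi^2\sigma^2j^2\quad(j\ge1).
\]
Our first result describes the packet at the edge.

\begin{theorem}\label{thm:edge}
For every critical point there are $\mathsf c_0,\mathsf c_1,\mathsf c_2\in(0,\infty)$ such that the following holds at that point as $\eta\downarrow0$. For all integers $m\ge1$ and all $r>0$,
\[
\sum_n n^m\,\Pi(n)\sim 2\mathsf c_2\,m!\Big(\sum_{j\ge1}\lambda_j^{-m}\Big)\ell^{2m-1},\qquad
\sum_{n\ge r\ell^2}\Pi(n)\sim\frac{2\mathsf c_2}{\ell}\sum_{j\ge1}e^{-\lambda_jr}.
\]
Moreover, $\Pi(0)=\mathsf c_0+(\mathsf c_1+o(1))/\ell$.
\end{theorem}

We may also approach the critical point, from any direction, while time grows. Call a sequence of real parameters $(E,\gamma,\eta,\theta)\to(E_*,\gamma_*,0,0)$ \emph{admissible} if
\[
\limsup\ \ell^2\max\{\eps,\eps+\theta\}<\lambda_1 .
\]
For $x<\lambda_1/\ell^2$ let
\[
F_\ell(x)=\frac{\sqrt{2x}}{\sigma}\cot\Big(\ell\,\frac{\sqrt{2x}}{\sigma}\Big).
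\]
This function is analytic in $x$. It equals $1/\ell$ at zero and becomes a hyperbolic cotangent for $x<0$.

\begin{theorem}\label{thm:window}
Put $\Lambda=\ell^{-1}+|\eps|^{1/2}+|\theta|^{1/2}$. Along every admissible sequence,
\begin{equation}\label{main1}
\sum_n(e^{\theta n}-1)\,\Pi(n)=\mathsf c_2\big(F_\ell(\eps)-F_\ell(\eps+\theta)\big)+o(\Lambda).
\end{equation}
Along every admissible sequence with $\theta=0$,
\begin{equation}\label{main2}
\Pi(0)=\mathsf c_0+\mathsf c_1F_\ell(\eps)+o(\Lambda)+O\big(|E-E_*|+|\gamma-\gamma_*|\big).
\end{equation}
\end{theorem}

Theorem~\ref{thm:window} is uniform enough to be integrated over the energy. Let $\gamma_{\rm c}$ be the largest $\gamma$ for which $\eps(E,\gamma)\ge0$ for some $E$. We will see that $\eps(\cdot,\gamma_{\rm c})$ has finitely many zeros, all of even order. Let $2k$ be the largest of these orders.

\begin{corollary}[Critical disorder]\label{cor:time}
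Let $\gamma=\gamma_{\rm c}$. For every integer $m\ge2$ there is $C_m\in(0,\infty)$ with
\[
\sum_n n^mP_T(n)\sim C_m(\log T)^{2m-1-1/k}\qquad\text{as }T\to\infty .
\]
For all sufficiently large $K$ we have $k=1$, so that the mean square displacement is asymptotic to $C_2(\log T)^2$.
\end{corollary}

\begin{remark}
The scaling function satisfies $\partial_\ell F_\ell(\eps)=-F_\ell(\eps)^2-2\eps/\sigma^2$, which is the Kosterlitz--Thouless flow. For $\eps>0$ it blows up at $\ell=\sqrt{\pi^2\sigma^2/(2\eps)}$, the critical strip width of~\cite{EMO,GHS}. We make no claim about later times. For $\eps<0$ it saturates at $\sqrt{2|\eps|}/\sigma$, in agreement with the square root singularity predicted in~\cite{RT}.

We treat Cauchy disorder only, because the law of the types is then explicit. For small $K$ we have not verified that $k=1$.
\end{remark}

We write $\br w=(1+|w|^2)^{1/2}$. The letters $c,C,\kappa$ denote positive constants that may change from line to line, and $\asymp$ means equality up to such constants. They may depend on $K$ and on fixed exponents, are locally uniform in $(E,\gamma)$, and do not depend on $\eta$ unless indicated.

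Section~\ref{sec:prep} introduces the branching structure and our tools. Section~\ref{sec:upper} deals with the upper side of the strip. Section~\ref{sec:lower} deals with the lower side and completes the proofs of both theorems. Corollary~\ref{cor:time} is derived in Section~\ref{sec:crit}, and the renewal theorem is proved in Appendix~\ref{app}.

\section{Proofs: General preparations}\label{sec:prep}

\subsection{The approximating branching process}

Parameters of independent Cauchy variables add under summation, and $x\mapsto-1/x$ maps $\Cau(w)$ to $\Cau(-1/w)$. Also, $\Cau(w)$ is the harmonic measure of $\HH$ seen from $w$. We use these facts freely. Let $h(w)=\Im w/\br w^2$, so that $h(-1/w)=h(w)$.

Remove one of the branches at $o$, let $G^+$ be the Green function of the remaining tree, and put
\[
\Gamma=G^+(o,o),\qquad Y=\Im\Gamma=\eta\sum_\vx|G^+(o,\vx)|^2,\qquad
\omega=\frac\eta Y\sum_\vx e^{\theta|\vx|}|G^+(o,\vx)|^2 .
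\]
An index $j\ge1$ denotes the same quantity for the subtree of the $j$th child of $o$. Put $V=V_o$, $Y_0=\eta$, $S=Y_0+\dots+Y_K$ and $p_j=Y_j/S$. The resolvent identity gives
\begin{equation}\label{rec}
\Gamma=\frac{-1}{\Omega},\quad \Omega=z-V+\sum_{j=1}^K\Gamma_j,\quad Y=\frac{S}{|\Omega|^2},\quad \omega=p_0+e^\theta\sum_{j=1}^Kp_j\omega_j .
\end{equation}
In particular $\omega$ does not depend on $V$. To obtain real types we project onto the boundary of $\HH$; compare~\cite{MD}. With independent standard Cauchy variables $U_0,U_1,\dots$, set
\[
X_j=\Re\Gamma_j+Y_jU_j,\quad W=E-V+\eta U_0+\sum_{j=1}^KX_j,\quad X=\frac{-1}W,\quad \xi=W-X_1 .
\]
Finally let
\begin{equation}\label{yy}
Z=\frac Y\eta,\qquad N=1+\sum_{j=2}^KZ_j,\qquad y=\frac{Z}{\br X^2},\qquad \hat y=\frac{N+Z_1}{\br W^2}.
\end{equation}
Then $y/\hat y=W^2/|\Omega|^2$ is close to one as long as the $Y_j$ are small. On the other hand $\hat y=\br W^{-2}+\sum_jJ_jy_j$ with $J_j=\br{X_j}^2/\br W^2$. This is the recursion for a sum over a branching random walk with types $X_j$ and displacements $\log J_j$.

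\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(i)] The triple $(\Gamma,X,\omega)$ has the same law as $(\Gamma_1,X_1,\omega_1)$, and $\xi$ is independent of the latter. The laws of $X$ and $\xi$ are $\Cau(g(z+i\gamma))$ and $\Cau(\zeta(z+i\gamma))$.
\item[(ii)] The set of $\theta$ with $\E\omega<\infty$ is open and contains $(-\infty,0]$.
\item[(iii)] For $0<s<\frac12$ we have $\E[\omega Y^s]\asymp\E[\omega h(\Gamma)^s]\asymp\eta^s\E[\omega y^s]$. Here $\omega$ may be replaced by any nonnegative function of the potential that does not depend on $V$.
\item[(iv)] With $\varpi(x)=q_{z+i\gamma}(-x)$ and sums over $1\le j\le K+1$,
\[
\sum_ne^{\theta n}\Pi(n)=\E\Big[\varpi\Big(\sum X_j\Big)\frac{1+e^\theta\sum\omega_jZ_j}{1+\sum Z_j}\Big],\qquad
\Pi(0)=\E\Big[\frac{\varpi(\sum X_j)}{1+\sum Z_j}\Big].
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Given the potential, $W$ has law $\Cau(\Omega)$, so $X$ has law $\Cau(\Gamma)$. The unconditional law is Lloyd's formula~\cite{Ll}: on the tree cut at depth $n$, induction shows that $X$ has law $\Cau(g_n)$, where $g_n$ is the Green function of that tree at $z+i\gamma$ without potential. Let $n\to\infty$ and use strong resolvent convergence.

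(ii) By \eqref{rec}, $\omega Y\le\omega/\eta$ and $\omega\le1+e^\theta\eta^{-1}\sum\omega_jY_j$. So $\E\omega<\infty$ if and only if $\sum e^{\theta n}\beta_n<\infty$, where $\beta_n=\sum_{|\vx|=n}\E|G^+(o,\vx)|^2$. Let $\vy'$ be a child of $\vy$. For $\vx$ in the subtree of $\vy'$, $G^+(o,\vx)$ is the product of $-G^+(o,\vy)$ and the Green function of that subtree. The first factor depends on the subtree only through $1/(w+\Gamma_{\vy'})$, where $\Im w\ge\eta$ and $|\Gamma_{\vy'}|\le1/\eta$. Resampling the subtree thus changes its modulus by at most a factor $1+2\eta^{-2}$. Hence $\beta_{n+m+1}\le C_\eta\beta_n\beta_m$. If the series converges, then $C_\eta e^{\theta(n+1)}\beta_n<1$ for some $n$, and it also converges for slightly larger $\theta$.

(iii) For $w\in\mathbb C$,
\begin{equation}\label{avg}
\E|w-V|^{-2s}\le C\br w^{-2s}\le C\,\E\br{w-V}^{-2s}.
\end{equation}
Since $h(\Gamma)=S/\br\Omega^2$, averaging over $V$ gives $\E[\omega Y^s]\le C\E[\omega h(\Gamma)^s]$. Given the potential, $|X|\le2|\Gamma|$ with probability at least $\frac12$, so $\E[\omega h(\Gamma)^s]\le C\eta^s\E[\omega y^s]$. Finally $\eta y\le Y$.

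(iv) On the full tree, $\eta\sum e^{\theta|\vx|}|G(o,\vx)|^2$ equals $\Im G(o,o)$ times the first fraction in the statement. The average of $\Im G(o,o)$ over $V$ is $\Im\big(-1/(z+i\gamma+\sum\Gamma_j)\big)$. This is the average of $\pi\varpi(\sum X_j)$ over the $U_j$. Letting $\theta\to-\infty$ gives the second formula.
\end{proof}

\subsection{The score operator}

Let $\mathfrak m=\Cau(i)$. We view $\R\cup\{\infty\}$ as a circle, using the chordal distance $|w-w'|/(\br w\br{w'})$. The symmetry in the next lemma goes back to~\cite{ATA}, and part (iii) describes the many-to-one chain.

\begin{lemma}\label{lem:spec}
Locally uniformly in $\zeta\in\HH$ there is $b_0\in(0,10^{-4}]$ with the following properties.
\begin{itemize}
\item[(i)] For complex $|s-\frac12|\le b_0$, the operator $A_s$ has a simple leading eigenvalue $\rho(s)$ with eigenfunction $f_s$, $f_s(0)=1$. Both are analytic in $s$ and real analytic in $\zeta$. The $f_s$ are uniformly H\"older continuous on the circle with exponent $\frac1{13}$, and $f_s\asymp1$ for real $s$.
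\item[(ii)] We have $\rho(s)=\rho(1-s)$, and $(\log\rho)''(s)\ge c$ for real $s$.
\item[(iii)] Let $(x_n,a_n)$ be the Markov chain on $\R^2$ with kernel
\[
QF(x,a)=\frac{\E[J^{1/2}f_{1/2}(x')F(x',a+\log J)]}{\rho(\frac12)f_{1/2}(x)} .
\]
From any starting point, $\E e^{|a_1-a_0|/4}\le C$ and $\P(|x_1|\le1,\ a_1\le a_0)\ge c$. For every $R$, the law of $(x_3,a_3-a_0)$ dominates $c_R$ times Lebesgue measure on $[1,2]\times[-R,R]$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $\E J=\br x^2(1+\Im\zeta)/|x+\zeta+i|^2\le C$. So $A_s$ is bounded and analytic for $0<\Re s<1$. It is real analytic in $\zeta$, because $\br\cdot^2q_\zeta$ is so in the supremum norm.

Write $A_{1/2}f(x)=\int t(x,w)f(-1/w)\,\mathfrak m(dw)$, where $t(x,w)\asymp\br x\br w/\br{w-x}^2$. The integral of $t$ in either variable is of order one, and this remains true if that variable is restricted to modulus at least one. Moreover $t\le C$ if one argument lies in $[-1,1]$, and $t\ge c$ if both do. In the product $t(x,w)t(-1/w,w')$ one factor is therefore bounded, so $A_{1/2}^2$ and $A_{1/2}^3$ have bounded kernels with respect to $\mathfrak m$. Integrating $t(x,w_1)t(-1/w_1,w_2)t(-1/w_2,w_3)$ over $|w_1|\ge1\ge|w_2|$ shows that the kernel of $A_{1/2}^3$ is also bounded below. A positive operator with such a power has a simple leading eigenvalue, a spectral gap and an eigenfunction of order one \cite[Theorem III.10.1]{Ha}. Analytic perturbation theory \cite[Chapter VII]{Ka} extends this to nearby $s$ and $\zeta$.

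Differentiating the kernel in $x$ gives $|f_s'|\le C$ on $\R$. For large $|x|$ and $|\xi|\le|x|^{1/2}$ we have $J=1+O(|x|^{-1/2})$ and $x'=O(1/|x|)$. By H\"older's inequality the other values of $\xi$ contribute $O(|x|^{-1/6})$. Thus $\rho(s)f_s(x)=1+O(|x|^{-1/6})$. For two points at small chordal distance $\delta$, use this estimate if both have modulus at least $\delta^{-6/13}$, and the bound on $f'_s$ otherwise.

(iii) The moment bound follows from $\E J\le C$. If $|\xi|\in[1,2]$ and $\xi x_0\ge0$, then $|x_1|\le1$ and $c\le J\le1$. Given $|x_1|\le1$, the density of $(x_2,x_3)$ is bounded below on compact subsets of $(0,\infty)^2$. Since $J=\br x^2x'^2/\br{x'}^2$, we have $a_3-a_1=\log(\br{x_1}^2x_2^2x_3^2/\br{x_3}^2)$. Now change variables from $x_2$ to $a_3$.

(ii) We have
\[
\int f_{1-s}(1/x)A_sf_s(x)\,\mathfrak m(dx)=\frac1\pi\iint\frac{f_{1-s}(1/x)}{\br x^{2-2s}}\,q_\zeta(-x-w)\,\frac{f_s(1/w)}{\br w^{2s}}\,dx\,dw .
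\]
The right side is invariant under $s\mapsto1-s$, and so is $\int f_{1-s}(1/x)f_s(x)\,\mathfrak m(dx)$, which is positive for real $s$. This gives the symmetry. For small real $\tau$, part (iii) shows that $f\mapsto\E[e^{i\tau(a_3-a_0)}f(x_3)]$ has norm at most $1-c\tau^2$. Hence $|\rho(\frac12+i\tau)|^3\le(1-c\tau^2)\rho(\frac12)^3$, so $(\log\rho)''(\frac12)\ge c$. Decrease $b_0$ if necessary.
\end{proof}

\subsection{Eigenfunctions on the half-plane}

We lift $f_{1-s}$ to $\HH$ by the Poisson transform, a classical device in harmonic analysis~\cite{He}. Put
\[
P(w,x)=\frac{\br x^2\Im w}{|w-x|^2},\qquad \varphi_s(w)=\int P(w,x)^sf_{1-s}(x)\,\mathfrak m(dx).
\]

\begin{lemma}\label{lem:phi}
Let $s=\frac12-v$ with $|v|\le b_0$.
\begin{itemize}
\item[(i)] $\E\varphi_s(-1/(w+\xi))=\rho(s)\varphi_s(w)$.
\item[(ii)] We have $\int P(w,x)^{\Re s}\,\mathfrak m(dx)\le Ch(w)^r$ with $r=\frac12-3b_0$, and with $r=s$ for fixed real $s<\frac12$. For real $s$ we have $\varphi_s\ge ch^s$.
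\item[(iii)] There are analytic functions $c_1,c_2$ of $v$ with $c_1(0)=c_2(0)=1$ such that, if $h=h(w)\le\delta\le1$ and $x\in\R$ is within chordal distance $\delta$ of $w$,
\[
\pi v\,\varphi_s(w)=c_1h^sf_s(x)-c_2h^{1-s}f_{1-s}(x)+O(\delta^{\frac12+\frac1{30}}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) The map $x\mapsto x'$ has Jacobian $J$ with respect to $\mathfrak m$, and we have $P(-1/(w+\xi),x')=P(w,x)/J$. So the left side equals $\int P(w,x)^sA_{1-s}f_{1-s}(x)\,\mathfrak m(dx)$. Now use $\rho(1-s)=\rho(s)$.

(ii) Parametrise the circle by $x=\tan\alpha$. Its rotations are the M\"obius maps of $\HH$ that fix $i$. They preserve $\mathfrak m$, $P$, $h$ and the chordal distance. Every $w$ is the image of a point $it$, $0<t\le1$, under the rotation by some angle $\alpha$. Then $h(w)=t/(1+t^2)$ and, writing $f$ for $f_{1-s}$ as a function of the angle,
\[
\varphi_s(w)=\frac{t^s}\pi\int_{-\pi/2}^{\pi/2}(t^2\cos^2\beta+\sin^2\beta)^{-s}f(\alpha+\beta)\,d\beta .
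\]
The bounds follow from $t\le P\le\min\{t/\sin^2\beta,1/t\}$.

(iii) Write the last integrand as $(t^2+\beta^2)^{-s}f(\alpha)+R_t(\beta)$. The quotient of $t^2\cos^2\beta+\sin^2\beta$ by $t^2+\beta^2$ is $1+O(\beta^2)$, and it differs from its value at $t=0$ by $O(t^2)$. By H\"older continuity,
\[
|R_0|\le C|\beta|^{\frac1{13}-2\Re s},\qquad |R_t-R_0|\le C|\beta|^{\frac1{13}-2\Re s}\min\{1,t^2/\beta^2\}.
\]
Hence $t^s\int R_t=t^s\int R_0+O(t^{\frac12+\frac1{30}})$. Substituting $\beta=tr$ gives
\[
v\int_{-\pi/2}^{\pi/2}\frac{d\beta}{(t^2+\beta^2)^{s}}=\Big(\frac\pi2\Big)^{2v}-c_2t^{2v}+O(t^2),
\]
where $c_2=1-2v\int_0^\infty(\br r^{-2s}-r^{-2s}\mathbf 1_{r>1})\,dr$. Therefore
\[
\pi v\varphi_s(w)=t^s\tilde f_s(\alpha)-c_2t^{1-s}f(\alpha)+O(t^{\frac12+\frac1{30}}),
\]
where $\tilde f_s$ is continuous, analytic in $s$, and $\tilde f_{1/2}=f_{1/2}$. For real $s<\frac12$, divide (i) by $t^s$ and let $t\downarrow0$. The ratio $h(w+\xi)/h(w)$ tends to $J$ and is at most $2\br\xi^2$. Dominated convergence gives $A_s\tilde f_s=\rho(s)\tilde f_s$. Thus $\tilde f_s=c_1f_s$ with $c_1=\tilde f_s(0)$, and by analytic continuation this holds for all $s$. Replacing $t$ by $h$ and $\tan\alpha$ by $x$ costs $O(\delta^{\frac12-b_0+\frac1{13}})$.
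\end{proof}

\subsection{A renewal theorem}

For a random pair $(\xi,N)$ with $N\ge1$, define the mean operators of the free and of the killed branching random walk by
\[
\cA F(x,a)=K\E\big[F(x',a+\log J)\big],\qquad
\cL F(x,a)=K\E\big[F(x',a+\log J)\,e^{-e^{-a}N/\br x^2}\big].
\]
Let
\[
e_s(x,a)=\frac{e^{sa}f_s(x)}{\int_0^\infty r^{-s}e^{-r}dr},\qquad \Theta_s=(\cA-\cL)e_s,\qquad\Theta=\Theta_{1/2}.
\]
Then $\cA e_s=K\rho(s)e_s$. If $\E N^{3/8}\le C$, H\"older's inequality gives $\E[J^{\Re s}N^{1/8}]\le C$, and hence
\begin{equation}\label{flux}
|\Theta_s(x,a)|\le Ce^{a\Re s}\min\{1,e^{-a/8}\}\qquad\text{for }|s-\hf|\le b_0 .
\end{equation}

\begin{proposition}\label{prop:renewal}
Let $\xi$ have law $\Cau(\zeta)$ with $K\rho(\frac12;\zeta)=1$. There is $b\in(0,b_0/2)$, depending only on $\zeta$, such that the following holds for the norm $\|F\|=\sup|F(x,a)|e^{-s_0a}$, where $s_0=\frac12-b$.

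Suppose $\E N^{3/8}<\infty$ and $\|\psi\|<\infty$. Then $\Psi=\sum_{n\ge0}\cL^n\psi$ converges absolutely at every point, and there is a number $\mathfrak c(\psi)$ with
\[
|\mathfrak c(\psi)|+\|\Psi-\mathfrak c(\psi)e_{1/2}\|\le C\|\psi\| .
\]
Here $C$ depends only on $\zeta$ and on a bound for $\E N^{3/8}$. If $\psi>0$, then $\mathfrak c(\psi)>0$.
\end{proposition}

The proof is in Appendix~\ref{app}. For a signed measure $\chi$ on $\R^2$ let $\|\chi\|=\int e^{s_0a}\,d|\chi|$ be the dual norm. The function $F=\Psi-\mathfrak c(\psi)e_{1/2}$ solves $F-\cL F=\psi-\mathfrak c(\psi)\Theta$. So whenever $\|\chi\|<\infty$,
\begin{equation}\label{stab}
\chi(\psi)=\mathfrak c(\psi)\,\chi(\Theta)+O\big(\|\psi\|\,\|\chi-\chi\cL\|\big).
\end{equation}
In words, an almost invariant measure is determined by the flux $\chi(\Theta)$ of killed particles.

\section{Proofs: The upper barrier}\label{sec:upper}

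We fix a critical point and an admissible sequence. All statements refer to sufficiently late terms, and $\rho,f_s,\varphi_s$ refer to $\zeta(z+i\gamma)$. Replacing $\theta$ by zero preserves admissibility. We assume $\E\omega<\infty$ until this is proved in Section~\ref{sec:transport}.

By Lemma~\ref{lem:spec}, $\log\rho(\frac12+v)$ is an analytic function of $v^2$ with positive derivative at zero. So the equation $e^\theta K\rho(\frac12+v)=1$ has a small solution $v_\theta$, real or purely imaginary, with $v_\theta^2=-(2+o(1))(\eps+\theta)/\sigma^2+O(\eta)$. Consequently
\begin{equation}\label{vtheta}
\liminf v_\theta^2\ell^2>-\pi^2,\qquad v_\theta=O(\Lambda),\qquad v_\theta\coth(v_\theta\ell)=F_\ell(\eps+\theta)+o(\Lambda).
\end{equation}

Let $\Gamma^\circ=-1/(\Gamma_1+\xi)$ and $\Delta_s=\varphi_s(\Gamma^\circ)-p_1\varphi_s(\Gamma)$. Combining \eqref{rec} with Lemmas~\ref{lem:basic}(i) and~\ref{lem:phi}(i), we obtain the exact identity
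\begin{equation}\label{identity}
\big(e^\theta K\rho(s)-1\big)\E[\omega\varphi_s(\Gamma)]=e^\theta K\,\E[\omega_1\Delta_s]-\E[p_0\varphi_s(\Gamma)] .
\end{equation}

\subsection{Moment estimates}

Define
\[
u=(\E Y^{1/4})^4,\qquad M=\E\big[(1+\omega)(1+(Y/u)^{1/4})\big].
\]
Then $u$ does not depend on $\theta$, and $M\le4$ if $\theta\le0$. Averaging over $V$ gives $\P(|\Gamma|>r)\le C/r$, so $\Omega$ is tight. As $Y\ge\eta/|\Omega|^2$, it follows that $u\ge c\eta$.

Put $S'=S-Y_1$. Given the potential, $\xi$ has law $\Cau(\Omega-\Gamma_1)$. Thus $|\Gamma_1+\xi-\Omega|=S'\br{U}$ for a standard Cauchy variable $U$ independent of the potential. With $r$ as in Lemma~\ref{lem:phi}(ii), we claim that
\begin{equation}\label{defect}
|\Delta_s|\le C\min\{Y_1,S'\br U\}^r,\qquad p_0|\varphi_s(\Gamma)|\le C\eta^r .
\end{equation}
Indeed, $h(\Gamma^\circ)\le Y_1$ and $h(\Gamma)\le S$ give the second bound and $|\Delta_s|\le CY_1^r$. Now suppose $\delta:=S'\br U/Y_1\le1$. Both $1-p_1$ and the hyperbolic distance from $\Gamma^\circ$ to $\Gamma$ are at most $\delta$. Hence $P(\Gamma,x)/P(\Gamma^\circ,x)\in[e^{-\delta},e^\delta]$, and $|\Delta_s|\le C\delta Y_1^r\le C(\delta Y_1)^r$.

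\begin{lemma}\label{lem:mom}
For each fixed $s\in[0,\frac12)$ we have $\E[\omega Y^s]\le CMu^s$ and $\E Y^s\le Cu^s$. Moreover $\P(Y\ge cu)\ge c$, and $u\to0$.
\end{lemma}

\begin{proof}
By interpolation we may assume $s\ge\frac12-b_0$. Then $e^\theta K\rho(s)-1$ has a positive limit, by Lemma~\ref{lem:spec}(ii). Lemmas~\ref{lem:basic}(iii) and~\ref{lem:phi}(ii), together with \eqref{identity} and \eqref{defect}, give
\[
\E[\omega Y^s]\le C\,\E\big[\omega_1Y_1^{s-1/4}\big]\,\E\big[(S'\br U)^{1/4}\big]\le CMu^s .
\]
The case $\theta=0$ is the second bound. The third follows from it by the Paley--Zygmund inequality.

Given the potential, the mean of $\log|\Gamma_1+\xi-x|$ is $\log|\Omega-x|$ for every real $x$. Jensen's inequality, applied inside the definition of $\varphi_s$, gives for real $s$
\begin{equation}\label{jensen}
\E[\varphi_s(\Gamma^\circ)\mid\text{potential}]\ge p_1^s\,\varphi_s(\Gamma).
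\end{equation}
Take $s=\frac12$, sum over the $K$ children, and use
\begin{equation}\label{concave}
\sum_{j=0}^Kp_j^{1/2}\ge1+c\min\{p_1,p_2\}^{1/2}.
\end{equation}
Since $ch^{1/2}\le\varphi_{1/2}\le Ch^{1/4}$, we find
\[
c\,\E\big[\min\{Y_1,Y_2\}^{1/2}/\br\Omega\big]\le\big(K\rho(\hf)-1\big)\E\varphi_{1/2}(\Gamma)+C\eta^{1/4}\longrightarrow0 .
\]
The left side is at least $cu^{1/2}$, because $\P(Y_1,Y_2\ge cu)\ge c$ and $\Omega$ is tight.
\end{proof}

\subsection{The boundary condition}

The right side of \eqref{identity} is carried by configurations with all $Y_j$ of order $u$. There the expansion of $\varphi_s$ applies, and it leads to
\[
D(s)=\E\Big[\Big(e^\theta K\omega_1\big(Y_1^s-p_1S^s\big)-p_0S^s\Big)\br W^{-2s}f_s(X)\Big].
\]
We have $|Y_1^s-p_1S^s|\le C\min\{Y_1,S'\}^{\Re s}\le C(Y_1S')^{\Re s/2}$ and $|p_0S^s|\le\eta^{\Re s}$. By Lemma~\ref{lem:mom}, $D$ is analytic for $|s-\frac12|\le b_0$, with $|D(s)|\le CMu^{\Re s}$.

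The next result says that the region $h\asymp1$ acts as an absorbing barrier at distance $\log(1/u)$.

\begin{proposition}\label{prop:bc}
Let $u'\asymp u$, $\ell'=\log(1/u')$, $\tilde D(s)=(u')^{-s}D(s)$ and $v=v_\theta$. Then
\[
\tilde D(\hf)=\tilde D'(\hf)\,v\coth(v\ell')+O\big(M(|v|+1/\ell')^2\big).
\]
In particular $\tilde D(\frac12)=O(M(|v|+1/\ell'))$.
\end{proposition}

\begin{proof}
For the moment let $v$ be any complex number with $|v|\le b_0$. Denote the right side of \eqref{identity} at $s=\frac12-v$ by $I(v)$, and put
\[
\mathcal R(v)=\pi vI(v)-c_1D(\hf-v)+c_2D(\hf+v).
\]

\emph{Step 1: $\mathcal R=O(Mu^{1/2+\kappa})$.} Let $\cG$ be the event that $Y_j\le u^{0.99}$ and $|U_j|\le u^{-0.01}$ for $0\le j\le K$, and that $|W|\ge u^{0.01}$. Markov's inequality, and an average over $V$ for the last condition, give
\begin{equation}\label{bad}
\E[1+\omega_1;\cG^c]\le CMu^{1/400}.
\end{equation}
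On $\cG$ both $\Omega$ and $\Gamma_1+\xi$ lie within $\delta=Cu^{0.98}$ of $W$. So Lemma~\ref{lem:phi}(iii) applies to $\Gamma$ and $\Gamma^\circ$ with $x=X$. Moreover $h(\Gamma)=S\br W^{-2}(1+O(\delta))$ and $h(\Gamma^\circ)=Y_1\br W^{-2}(1+O(\delta))$. The contribution of $\cG$ to $\mathcal R$ is therefore $O(M\delta^{\frac12+\frac1{30}})=O(Mu^{0.52})$.

On $\cG^c$ we bound each term separately. By \eqref{defect} and Lemma~\ref{lem:mom}, with $r=\frac12-3b_0$,
\[
\E\big[\omega_1|\Delta_s|^{3/2}\big]\le C\,\E\big[\omega_1(Y_1S'\br U)^{3r/4}\big]\le CMu^{3r/2}.
\]
The remaining terms of $I$ and $D$ obey the same bound. By H\"older's inequality and \eqref{bad}, the contribution of $\cG^c$ is $O(Mu^{r+1/1200})$. This suffices, as $b_0\le10^{-4}$.

\emph{Step 2: Solving for $\tilde D(\frac12)$.} The function $\mathcal R$ is analytic and vanishes at zero. By the Schwarz lemma, $\mathcal R(v)/v$ satisfies the bound of Step~1 too. Write $c_2/c_1=e^{-2v\lambda(v)}$ with $\lambda$ analytic and bounded near zero, and let $L=\ell'+\lambda(v)$. Now take $v=v_\theta$, so that $I(v)=0$ by \eqref{identity}. We obtain
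\[
\frac{e^{vL}\tilde D(\frac12-v)-e^{-vL}\tilde D(\frac12+v)}{2v}=O(Mu^\kappa),
\]
read as a limit if $v=0$. Since $|\tilde D|\le CM$, Cauchy's estimates turn this into
\[
\frac{\sinh(vL)}v\big(\tilde D(\hf)+O(M|v|^2)\big)-\cosh(vL)\big(\tilde D'(\hf)+O(M|v|^2)\big)=O(Mu^\kappa).
\]
We have $\ell'\to\infty$ and $\ell'\le\ell+C$. So \eqref{vtheta} gives $|v/\sinh(vL')|\le C/\ell'$ whenever $L'=\ell'+O(1)$. Differentiating in $L'$ shows that $v\coth(vL)=v\coth(v\ell')+O(\ell'^{-2})$, and this is $O(|v|+1/\ell')$. The claim follows.
\end{proof}

\begin{lemma}\label{lem:scale}
We have $u\asymp\eta$.
\end{lemma}

\begin{proof}
Take $\theta=0$ and $u'=u$. Proposition~\ref{prop:bc} gives $D(\frac12)=o(u^{1/2})$. On the other hand, by \eqref{concave}, Lemma~\ref{lem:mom} and the tightness of $W$,
\[
D(\hf)=\E\Big[\Big(\sum_{j=1}^KY_j^{1/2}-S^{1/2}\Big)\frac{f_{1/2}(X)}{\br W}\Big]\ge cu^{1/2}-C\eta^{1/2}.\qedhere
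\]
\end{proof}

We may therefore take $u'=\eta$. With $\cD_\theta(s)=\eta^{-s}D(s)$, the outcome of this section is
\begin{equation}\label{bc}
\cD_\theta(\hf)=\cD_\theta'(\hf)\,F_\ell(\eps+\theta)+o(M\Lambda)=O(M\Lambda).
\end{equation}

\section{Proofs: The lower barrier}\label{sec:lower}

We now show that $\cD_\theta(\frac12)$ is a flux in the sense of \eqref{stab}, and that it determines our observables. As is usual for smoothing transforms~\cite{DL}, we pass to Laplace transforms. The norms are those of Proposition~\ref{prop:renewal} at the fixed critical point. The operator $\cL$ is formed with $\xi=W-X_1$ and $N$ from \eqref{yy}, and $\E N^{3/8}\le C$ by Lemmas~\ref{lem:mom} and~\ref{lem:scale}.

\subsection{Linearisation}

Define measures on $\R^2$ by
\begin{align*}
\mu_\theta(F)&=\E\Big[\omega\int ye^{-a}\exp(-ye^{-a})F(X,a)\,da\Big],\\
\varsigma(F)&=\E\Big[p_0\int\hat ye^{-a}\exp(-\hat ye^{-a})F(X,a)\,da\Big],\\
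\nu(F)&=\E\int\big(1-\exp(-ye^{-a})\big)F(X,a)\,da .
\end{align*}
Let $\hat\nu$ be defined like $\nu$, with $\hat y$ in place of $y$. Since $p_0\hat y^{s}\le1$, we have $\varsigma(e^{sa})\le C$ for $s$ in compact subsets of $(0,1)$.

\begin{lemma}\label{lem:lin}
\begin{itemize}
\item[(i)] $\|\mu_\theta-\varsigma-e^\theta\mu_\theta\cL\|\le CM\eta^\kappa$ and $\|\nu-\hat\nu\|\le C\eta^\kappa$.
\item[(ii)] $\cD_\theta(s)=e^\theta\mu_\theta(\Theta_s)-\varsigma(e_s)$ for $|s-\frac12|<b$.
\item[(iii)] $\cD_0(s)=s\big(\nu(\cA e_s)-\hat\nu(e_s)\big)$ for $s_0<s<\frac12$.
\item[(iv)] $M\asymp1+\|\mu_\theta\|$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Differentiating in $\log y$ shows that replacing $y$ by $\hat y$ changes $\mu_\theta$ by at most $C\E[\omega|y^{s_0}-\hat y^{s_0}|]$ in norm. The same holds for $\nu$, with $\omega=1$. On $\cG$ we have $y/\hat y=1+O(\eta^{0.97})$. For $\cG^c$, fix $s\in(s_0,\frac12)$ and note that
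\[
y\le Z,\qquad\omega\hat y^s\le1+e^\theta\sum_j\omega_jZ_j^s,\qquad\omega\le1+e^\theta\sum_j\omega_j .
\]
H\"older's inequality, \eqref{bad} and Lemma~\ref{lem:mom} bound the total error by $CM\eta^\kappa$.

After the replacement, insert the recursion for $\omega$. The term $p_0$ gives $\varsigma$. For the others use $p_1\hat y=J_1y_1$ and $\hat y=J_1(y_1+N/\br{X_1}^2)$. Shifting $a$ by $\log J_1$ shows that they sum to $e^\theta\mu_\theta\cL$.

(ii), (iii) For real $s<\frac12$ the same substitution gives
\[
\mu_\theta(\cA e_s)=K\E[\omega_1(J_1y_1)^sf_s(X)],\qquad \mu_\theta(\cL e_s)=K\E[\omega_1p_1\hat y^sf_s(X)].
\]
Similarly $\varsigma(e_s)=\E[p_0\hat y^sf_s(X)]$, $s\hat\nu(e_s)=\E[\hat y^sf_s(X)]$ and $s\nu(\cA e_s)=\mu_0(\cA e_s)$. Compare with the definition of $D$. In (ii) both sides are analytic, by \eqref{flux}.

(iv) Lemma~\ref{lem:basic}(iii) gives $\|\mu_\theta\|\asymp\E[\omega Z^{s_0}]$, which is at most $CM$. Conversely $Z^{1/4}\le1+Z^{s_0}$, and $p_1\le Z_1^{s_0}$ gives $\E\omega\le1+e^\theta K\E[\omega Z^{s_0}]$.
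\end{proof}

We next fix a reference system. At the critical point, with $\theta=0$, choose a sequence $\eta\downarrow0$ along which $(X,Z)$ converges in law. Quantities formed from the limit carry a star. The limit has $\E Z^s<\infty$ for $s<\frac12$. Since $\Omega-W\to0$ in probability, it satisfies the recursion with $y=\hat y$ exactly. So Lemma~\ref{lem:lin}(i)--(iii) hold for it without error terms.

\begin{lemma}\label{lem:star}
We have $\cD_*(\frac12)=0$ and $\mathsf a:=-\cD_*'(\frac12)>0$.
\end{lemma}

\begin{proof}
The integrand of $\cD_0(\frac12)$ is bounded in $L^{3/2}$, so the first claim follows from \eqref{bc}.

Let $\dot e$ and $\psi$ be the derivatives of $e_s$ and $\Theta_s$ at $s=\frac12$ in the starred system. Since $K\rho(\frac12)=1$ and $\rho'(\frac12)=0$, we have $\psi=\dot e-\cL_*\dot e$. By \eqref{flux}, $\|\psi\|<\infty$. Let $\Psi=\sum\cL_*^n\psi$, and apply $\mu_*=\varsigma_*+\mu_*\cL_*$ to $\Psi-\mathfrak c_*(\psi)e_{1/2}$. As $\cD_*(\frac12)=0$, this gives $\mu_*(\psi)=\varsigma_*(\Psi)$. By Lemma~\ref{lem:lin}(ii),
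\[
\mathsf a=\varsigma_*(\dot e-\Psi),\qquad\text{where}\qquad\dot e-\Psi=\lim_{n\to\infty}\cL_*^n\dot e .
\]
Now $\dot e=(a+O(1))e_{1/2}$, so its negative part $\dot e_-$ has finite norm. Proposition~\ref{prop:renewal} gives $\cL_*^n\dot e_-\to0$, and hence $\dot e-\Psi\ge0$. For $a\ge0$ we also have $\Psi=O(e_{1/2})$. So $\dot e-\Psi>0$ for all large $a$, a region of positive $\varsigma_*$-measure.
\end{proof}

\subsection{The return probability}

With $\lambda=e^{-a}/\br x^2$ and sums over $2\le j\le K+1$, define
\[
\psi_1(x,a)=(K+1)\E\Big[\varpi\Big(x+\sum X_j\Big)e^{-\lambda(1+\sum Z_j)}\Big],\qquad\psi_0=\lambda\psi_1 .
\]
Since $\E\varpi(x+\sum X_j)\le C\br x^{-2}$, we have
\begin{equation}\label{psi}
0<\psi_0,\psi_1\le C\min\{1,e^{a/2}\}.
\end{equation}

\begin{proposition}\label{prop:return}
Formula \eqref{main2} holds with $\mathsf c_0=\Pi_*(0)$ and $\mathsf c_1=2\mathsf a\,\mathfrak c_*(\psi_{0,*})$. Moreover $\cD_0'(\frac12)\to-\mathsf a$, and $\cL$, $\Theta$, $\psi_1$ converge in norm to their starred versions.
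\end{proposition}

Here $\Pi_*(0)$ is defined by the formula in Lemma~\ref{lem:basic}(iv). Both constants are positive.

\begin{proof}
Let $\theta=0$ and $d=|E-E_*|+|\gamma-\gamma_*|+\eta$.

\emph{Step 1: Matching the types.} Give $X$ and the $X_j$ the starred law, but keep the conditional law of $Z$ given $X$. Give $E-V+\eta U_0$ the law $\Cau(E_*+i\gamma_*)$, and replace $f_s$ and $\varpi$ by their starred versions. We mark the resulting quantities with a bar. Each change of law has density $1+O(d)$. Hence $\nu$, $\hat\nu$, $\cD_0$, $\Pi(0)$, $\cL$, $\Theta$ and $\psi_1$ change by $O(d)$ in their respective norms. Put $\chi=\bar\nu-\nu_*$.

\emph{Step 2: An exact linearisation.} In the barred version of $\hat\nu(F)$, replace the $K$ pairs $(X_j,Z_j)$ by starred pairs, one at a time. At each replacement write
\[
1-e^{-A-B}=(1-e^{-B})+(1-e^{-A})e^{-B},
\]
where $A=e^{-a}Z_j/\br W^2$ belongs to the pair being replaced. The first term cancels, because the laws of $X_j$ agree. Shifting $a$ as before, we find that the barred and starred values of $\hat\nu(F)$ differ by $\chi(\cL^\sharp F)$. Here $\sharp$ means that a uniformly distributed number of the remaining pairs are barred and the others are starred. Lemma~\ref{lem:lin}(i) and (iii) now give
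\begin{equation}\label{chi}
\|\chi-\chi\cL^\sharp\|=O(d+\eta^\kappa),\qquad s\chi(\Theta^\sharp_s)=\bar\cD_0(s)-\cD_*(s)=\cD_0(s)-\cD_*(s)+O(d).
\end{equation}
The second formula extends to $|s-\frac12|<b$ by analyticity. The same replacement in Lemma~\ref{lem:basic}(iv), with $(1+\sum Z_j)^{-1}=\int_0^\infty e^{-\lambda(1+\sum Z_j)}d\lambda$, gives
\begin{equation}\label{pizero}
\Pi(0)=\Pi_*(0)-\chi(\psi_0^\sharp)+O(d).
\end{equation}

\emph{Step 3: Convergence.} By \eqref{chi}, \eqref{bc} and Lemma~\ref{lem:star}, $\chi(\Theta^\sharp)=O(\Lambda+d)$. Applying \eqref{stab} to $\cL^\sharp$ shows that $\|\chi\|=O(\Lambda+d)\to0$. Then \eqref{chi} gives $\cD_0\to\cD_*$ uniformly near $\frac12$, so $\cD_0'(\frac12)\to-\mathsf a$.

Let $\Phi(x,\lambda)=\E[e^{-\lambda Z}\mid X=x]$. With $X$ of the starred law,
\[
\|\chi\|=\E\int|\Phi-\Phi_*|\big(X,e^{-a}/\br X^2\big)\,e^{s_0a}\,da .
\]
Both functions are monotone in $\lambda$, and $\Phi_*(x,\cdot)$ decreases continuously from one to zero. Passing to almost surely convergent subsequences, we conclude that $\E\sup_\lambda|\Phi-\Phi_*|(X,\lambda)\to0$. Condition on the types and use H\"older's inequality with $\E J\le C$. Uniformly in $(x,a)$, this gives
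\[
|\cL^\sharp F-\cL_*F|\le o(1)\|F\|e^{s_0a},\qquad|\Theta^\sharp-\Theta_*|\le o(1)e^{a/2},\qquad|\psi_i^\sharp-\psi_{i,*}|\le o(1).
\]
Interpolating with \eqref{flux} and \eqref{psi}, we get convergence in norm, since $\frac38<s_0<\frac12$. The same argument applies to the barred quantities, and by Step~1 to the original ones.

\emph{Step 4: Conclusion.} We may now replace $\sharp$ by a star in \eqref{chi} and \eqref{pizero}, at $s=\frac12$, at the cost of $o(\|\chi\|)$. Then \eqref{stab} for $\cL_*$ gives
\[
\Pi(0)=\Pi_*(0)-2\mathfrak c_*(\psi_{0,*})\cD_0(\hf)+o(\Lambda)+O(d).
\]
By \eqref{bc}, $\cD_0(\frac12)=-\mathsf aF_\ell(\eps)+o(\Lambda)$.
\end{proof}

\subsection{The displacement}\label{sec:transport}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
It remains to prove \eqref{main1}. By \eqref{stab} and Proposition~\ref{prop:return}, for $\|\chi\|<\infty$ and uniformly in $\|\psi\|\le1$,
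\begin{equation}\label{stab2}
\chi(\psi)=\mathfrak c_*(\psi)\chi(\Theta)+O(\|\chi-\chi\cL\|)+o(\|\chi\|).
\end{equation}
Taking the supremum over $\psi$ gives $\|\chi\|\le C|\chi(\Theta)|+C\|\chi-\chi\cL\|$.

First take $\chi=\mu_\theta$. By Lemma~\ref{lem:lin} and \eqref{bc},
\[
M\le C+CM(\Lambda+|\theta|+\eta^\kappa).
\]
So $M$ is bounded along every admissible sequence on which it is finite. Suppose it were infinite for infinitely many terms. By Lemma~\ref{lem:basic}(ii) and monotone convergence, we could lower $\theta$ in these terms, keeping it positive, so that $M$ is finite but tends to infinity. The new sequence is admissible, which is a contradiction. Hence $\E\omega<\infty$ and $M=O(1)$.

Now take $\chi=\mu_\theta-\mu_0$. As $\varsigma$ does not depend on $\theta$, Lemma~\ref{lem:lin} gives
\[
\|\chi-\chi\cL\|=O(|\theta|+\eta^\kappa)=o(\Lambda),\qquad\chi(\Theta_s)=\cD_\theta(s)-\cD_0(s)+O(|\theta|).
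\]
By \eqref{bc} we get $\|\chi\|=O(\Lambda)$. It follows that $\cD_\theta-\cD_0\to0$ uniformly near $\frac12$, so $\cD_\theta'(\frac12)\to-\mathsf a$. Using \eqref{bc} again,
\[
\chi(\Theta)=\mathsf a\big(F_\ell(\eps)-F_\ell(\eps+\theta)\big)+o(\Lambda).
\]
Finally, Lemma~\ref{lem:basic}(iv) gives
\[
\sum_n(e^{\theta n}-1)\Pi(n)=(e^\theta\mu_\theta-\mu_0)(\psi_1)=\chi(\psi_{1,*})+o(\Lambda).
\]
By \eqref{stab2}, formula \eqref{main1} holds with $\mathsf c_2=\mathsf a\,\mathfrak c_*(\psi_{1,*})>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
The statement about $\Pi(0)$ is a special case of \eqref{main2}. For the rest suppose, more generally, that $(E,\gamma)\to(E_*,\gamma_*)$ with $\eps\ell^2\to x<\lambda_1$. The partial fraction expansion of the cotangent reads $\ell F_\ell(x/\ell^2)=1-2\sum_jx/(\lambda_j-x)$. So for $0\le\vartheta<\lambda_1-x$, formula \eqref{main1} gives
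\[
\ell\sum_n\big(e^{\vartheta n/\ell^2}-1\big)\Pi(n)\longrightarrow2\mathsf c_2\int_0^\infty(e^{\vartheta r}-1)\sum_j\lambda_je^{-(\lambda_j-x)r}\,dr .
\]
The left sides are power series in $\vartheta$ with nonnegative coefficients. By Vitali's theorem they converge near zero together with all derivatives. Thus
\begin{equation}\label{moments}
\ell^{1-2m}\sum_nn^m\Pi(n)\longrightarrow2\mathsf c_2\,m!\sum_j\frac{\lambda_j}{(\lambda_j-x)^{m+1}} .
\end{equation}
The first derivative is the moment generating function of the finite measure $\sum_n(n/\ell)\Pi(n)\delta_{n/\ell^2}$, which therefore converges weakly. Take $x=0$ and integrate $t^{-1}\mathbf 1_{t\ge r}$ against this measure to obtain the profile.
\end{proof}

\section{Proofs at the critical disorder}\label{sec:crit}

We first describe the function $\eps$.

\begin{lemma}\label{lem:L2}
The number $\gamma_{\rm c}$ exists and is at least $K-1$. The function $\eps(\cdot,\gamma_{\rm c})$ is nonpositive and has a finite nonempty set of zeros, all of even order. For large $K$ its only zero is $E=0$, and it has order two.
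\end{lemma}

\begin{proof}
Write $\varrho(\zeta)=\rho(\frac12;\zeta)$. The law $\Cau(g)$ is stationary for $x\mapsto x'$. Take logarithms in $A_{1/2}f_{1/2}=\varrho f_{1/2}$, apply Jensen's inequality and integrate against this law. This gives $\log\varrho\ge\E\log|x'|=\log|g|$. As $g(i(K-1))=i/K$, we have $\eps(0,K-1)\ge0$.

Let $\zeta=\alpha+i\beta$. On $L^2(\R)$ let $\tau_\alpha$ be translation by $\alpha$, let $\mathcal C$ be convolution with $q=q_{i\beta/2}$, and let $\mathcal Jf(x)=|x|^{-1}f(-1/x)$, a unitary involution. Division by $\br x$ conjugates $A_{1/2}$ to $\tau_\alpha\mathcal C^2\mathcal J$. Hence $\tau_\alpha B$, where $B=\mathcal C\mathcal J\mathcal C$, has a positive unit eigenvector $\phi$ with eigenvalue $\varrho(\zeta)$.

If $I$ is multiplication by $\mathbf 1_{[-1,1]}$, then $\mathcal J=I\mathcal J+\mathcal JI$, and $I\mathcal C$ has Hilbert--Schmidt norm $O(\beta^{-1/2})$. So $B$ is compact, self-adjoint and positivity preserving, and its operator norm is $\varrho(i\beta)$. We obtain
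\[
\varrho(\zeta)\le\varrho(i\beta)=O(\beta^{-1/2}),\qquad \varrho(\zeta)^2\le\|B\tau_\alpha B\|_{\rm op}\to0\quad\text{as }|\alpha|\to\infty,
\]
the latter locally uniformly in $\beta$. Therefore the set $\{\eps\ge0,\ \gamma\ge K-1\}$ is compact and nonempty. The first two claims follow, as $\eps$ is real analytic.

From now on constants do not depend on $K$, and $\beta$ is large. We have $\|q\|_2^2=1/(\pi\beta)$ and $\|\tau_xq-q\|_2\le C|x|\beta^{-3/2}$. Hence $I\mathcal Cf=\br{q,f}\mathbf 1_{[-1,1]}+O(\beta^{-3/2})\|f\|_2$. Splitting at $|x|=\beta$, we also get
\[
\mathcal C\mathcal J\mathbf 1_{[-1,1]}=\mathcal C\big(|x|^{-1}\mathbf 1_{|x|\ge1}\big)=2(\log\beta)\,q+O(\beta^{-1/2})\quad\text{in }L^2 .
\]
So $B=4(\log\beta)\br{q,\cdot}\,q+O(1/\beta)$. The top unit eigenvector $\phi_0$ of $B$ is thus within $o(1)$ of $q/\|q\|_2$, and $B$ has norm at most $\frac12\varrho(i\beta)$ on its orthogonal complement. It follows that
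\[
\|\tau_\alpha\phi_0-\phi_0\|_2\ge c\min\{1,|\alpha|/\beta\}.
\]
For $|\alpha|\le\beta$ this comes from the Fourier mass of $\phi_0$ in $[1/\beta,2/\beta]$. Otherwise it comes from $\br{q,\tau_\alpha q}\le\frac12\|q\|_2^2$.

Let $\delta$ be the norm of the part of $\phi$ orthogonal to $\phi_0$. The equation $\tau_\alpha B\phi=\varrho(\zeta)\phi$ gives $1-\delta^2\le\varrho(\zeta)^2/\varrho(i\beta)^2\le1-\frac34\delta^2$ and $\|\tau_\alpha\phi_0-\phi_0\|_2\le C\delta$. Hence
\[
\log\varrho(\alpha+i\beta)\le\log\varrho(i\beta)-c\min\{1,\alpha^2/\beta^2\}.
\]
Comparing densities also gives $|\log\varrho(i\beta)-\log\varrho(i\beta')|\le|\log(\beta/\beta')|$.

Finally, $g$ is the Stieltjes transform of a symmetric probability measure. So $|g(E+i\gamma)|\le1/\gamma$, $|\Re g(E+i\gamma)|\le|E|/\gamma^2$ and
\[
|\Im g(E+i\gamma)-\Im g(i\gamma)|\le\gamma^{-1}\min\{1,E^2/\gamma^2\}.
\]
For $\gamma\ge K-1$ and large $K$ we conclude that
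\[
\eps(E,\gamma)\le\eps(0,\gamma)-(c-CK/\gamma^2)\min\{1,E^2/\gamma^2\}.
\]
As $K/\gamma^2\to0$, this proves the last claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:time}]
By \eqref{plancherel} we must integrate $\mathcal M(E)=\sum_nn^m\Pi(n)$.

\emph{Step 1: Energies near a zero.} Let $E_*$ be a zero of order $2k'$. Apply \eqref{main1} with $\theta=|\eps|+\lambda_1/(2\ell^2)$. Since \eqref{main1} holds along every admissible sequence, for $E$ in a fixed neighbourhood of $E_*$ and small $\eta$ we have
\[
\mathcal M(E)\le m!\,\theta^{-m}\sum_n(e^{\theta n}-1)\Pi(n)\le C\big(\ell^{-1}+|E-E_*|^{k'}\big)^{1-2m}.
\]
Substitute $E=E_*+r\ell^{-1/k'}$. Then $\ell^{1-2m}\mathcal M(E)$ has a positive limit for each $r$ by \eqref{moments}, and it is at most $C(1+|r|^{k'})^{1-2m}$. By dominated convergence, the integral over the neighbourhood is asymptotic to a positive multiple of $\ell^{2m-1-1/k'}$. It remains to show that all other energies contribute $O(1)$.

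\emph{Step 2: Other bounded energies.} Let $\omega^{(n)}=Z^{-1}\sum_{|\vx|=n}|G^+(o,\vx)|^2\le1$. Comparing coefficients of $e^{\theta n}$ in Lemma~\ref{lem:basic}(iv) gives
\begin{equation}\label{crude}
\Pi(n+1)\le C\,\E\big[\omega^{(n)}\min\{1,Z\}\big].
\end{equation}
On a compact set of energies with $\eps<0$, choose $s<\frac12$ so that $K\rho(s)\le1-c$ for small $\eta$. We have $\omega^{(0)}=p_0$ and $\omega^{(n+1)}=\sum_{j\ge1}p_j\omega_j^{(n)}$. So \eqref{jensen} and \eqref{defect}, which hold for all parameters, give $\E[\omega^{(n)}\varphi_s(\Gamma)]\le C(K\rho(s))^n\eta^s$. By \eqref{crude} and Lemma~\ref{lem:basic}(iii), $\Pi(n)\le C(1-c)^n$.

\emph{Step 3: Large energies.} We use the argument of Aizenman and Molchanov~\cite{AM}. Let $t(\vx)=\E|G^+(o,\vx)|^{1/2}$, a bounded function. As a function of $V_\vx$, $G^+(o,\vx)$ is a multiple of $1/(V_\vx-w)$. For $|E|\ge2$, restricting to $|V|\le1$ and using \eqref{avg} shows that
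\[
\E\big[|V-z|^{1/2}|V-w|^{-1/2}\big]\ge c|E|^{1/2}\,\E|V-w|^{-1/2}.
\]
The resolvent equation then gives $c|E|^{1/2}t(\vx)\le\mathbf 1_{\vx=o}+\sum_{\vy\sim\vx}t(\vy)$. For large $|E|$, iteration yields $t(\vx)\le(C|E|^{-1/2})^{|\vx|+1}$. The right side of \eqref{crude} is at most $C\sum_{|\vx|=n}t(\vx)$, so $\Pi(n)\le(C|E|^{-1/2})^n$ for $n\ge1$. This handles $n\ge3$. For $n\le2$ use $\int\Pi(n)\,dE\le1$.
\end{proof}

\appendix

\section{Appendix: Proof of the renewal theorem}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:renewal}]
Dividing functions by $e_{1/2}$ turns $\cA$ into the Markov kernel $Q$ of Lemma~\ref{lem:spec}(iii). It turns $\cL$ into the kernel $Q'\le Q$ of the same chain with killing. By \eqref{flux}, $(Q-Q')1\le C\min\{1,e^{-a/8}\}$. In the new normalisation we may assume $|\psi|\le e^{-ba}$. We must show that $\Psi=\sum Q'^n\psi$ lies within $Ce^{-ba}$ of a bounded constant. Let $\tau_L$ be the first time at which the chain without killing has $a_n<L$.

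\emph{Step 1: Occupation times.} For $b\le b_0$, the function $k_b=e_{1/2-b}/e_{1/2}\asymp e^{-ba}$ satisfies $Qk_b=(1+\delta_b)k_b$, where $\delta_b>0$ by Lemma~\ref{lem:spec}(ii). Start from $a_0\ge L$, and put $\tau=\min\{\tau_L,n\}$ and $\Sigma=\E\sum_{i<\tau}k_b(x_i,a_i)$. If $a_\tau<L-R$, the last step was below $-R$. By Lemma~\ref{lem:spec}(iii),
\[
\delta_b\Sigma\le\E k_b(x_\tau,a_\tau)\le Ce^{-b(L-R)}+Ce^{-R/8}\Sigma .
\]
Choosing $R$ large and letting $n\to\infty$, we get
\begin{equation}\label{green}
\E\sum_{n\le\tau_L}e^{-b(a_n-L)}\le C_b .
\end{equation}
Since $\rho'(\frac12)=0$, the process $a_n+\partial_s\log f_s(x_n)|_{s=1/2}$ is a martingale. When it is stopped at $\tau_L$, its negative part is bounded in $L^1$, so it converges. On $\{\tau_L=\infty\}$ the $a_n$ would thus stay bounded, and the sum in \eqref{green} would diverge. Hence $\tau_L<\infty$ almost surely.

\emph{Step 2: A bound for $\Psi$.} Let $v_b(a)=\max\{1,e^{-ba}\}$ and $\tau=\tau_0+2$. With probability at least $c$, the step after $\tau_0$ leads to $|x|\le1$ and $a<0$. The next step then kills with probability at least $1-e^{-1/2}$, because $N\ge1$. Also $\E v_{b_0}(a_\tau)\le Cv_{b_0}(a_0)$, by \eqref{green} and the moment bound for the steps. For $b<b_0/2$, the inequalities of Cauchy--Schwarz and Jensen give
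\[
\E[v_b(a_\tau);\text{ alive at time }\tau]\le(1-c)^{1/2}C^{b/b_0}\,v_b(a_0).
\]
For small $b$ the factor is less than one. By \eqref{green}, the times before $\tau$ contribute at most $C_bv_b(a_0)$ to $\sum Q'^n|\psi|$. Iterating, we find $\sum Q'^n|\psi|\le C_bv_b$.

\emph{Step 3: Decay of the oscillation.} By Step~2, $\Psi-Q\Psi=\psi-(Q-Q')\Psi=O(e^{-ba})$. Now let $\tau=\tau_L+3$. Optional stopping and \eqref{green} give, for $a_0\ge L$,
\[
\Psi(x_0,a_0)=\E\Psi(x_\tau,a_\tau)+O(e^{-bL}).
\]
Use \eqref{green} with $b_0$, together with Lemma~\ref{lem:spec}(iii). They show that $\P(a_\tau<L-j)\le Ce^{-b_0j}$, and that the law of $(x_\tau,a_\tau)$ dominates $c$ times Lebesgue measure on $[1,2]\times[L,L+1]$. These two constants depend neither on $b$ nor on the starting point. Let $o(L)$ be the oscillation of $\Psi$ on $\{a\ge L\}$. Comparing two starting points and cancelling the common part of their laws gives, for every integer $R\ge1$,
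\[
o(L)\le(1-c)\,o(L-R)+C\sum_{j\ge R}e^{-b_0j}\,o(L-j-1)+C_be^{-bL}.
\]
Choose $R$ large and then $b$ small, so that
\[
(1-c)e^{bR}+C\sum_{j\ge R}e^{-b_0j+b(j+1)}\le1-c/2 .
\]
The quantity $\bar o=\sup_{L'\le L}e^{bL'}o(L')$ is finite by Step~2 and satisfies $\bar o\le(1-c/2)\bar o+C_b$. Hence $o(L)\le Ce^{-bL}$ for all real $L$. So $\Psi$ has a limit $\mathfrak c(\psi)$ as $a\to\infty$, with the required bounds.

\emph{Step 4: Positivity.} Let $\psi>0$, and keep $\tau$ and $c$ from Step~3. By \eqref{green}, the probability of being killed by time $\tau$ is at most $Ce^{-bL}$. Fix $L$ so that this is below $c/4$. Choose $\delta>0$ with $\psi\ge\delta$ on half of $[1,2]\times[L,L+1]$. Then $\Psi\ge c\delta/4$ on $\{a\ge L\}$, so $\mathfrak c(\psi)>0$.
\end{proof}

\end{document}
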